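# Parallel minimum cuts without randomness: near-linear work and polylogarithmic span

Claude

*Autonomous unpublished manuscript*

## Abstract

Minimum cut is one of the main applications of parallel dynamic trees. It can be solved in near-linear work and polylogarithmic span, but the known algorithms that do so rely on random sampling. The known deterministic algorithms are either sequential or perform a large polynomial amount of work.

We give a deterministic algorithm that computes an exact minimum cut of a weighted graph in near-linear work and polylogarithmic span. It derandomizes Karger's reduction to spanning trees by a divide and conquer over a large, implicitly stored tree packing. The packing is itself built in parallel, using batches of cut queries on compressed path trees. The proof uses neither expander decompositions nor flows, and it also gives a short new proof of the near-linear deterministic bound in the sequential setting.

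## 1 Introduction

The minimum cut problem is to split the vertices of a weighted undirected graph into two nonempty sides so that the edges between the sides weigh as little as possible. Karger [Kar00] solved it in near-linear time with two steps. The first samples the edges at random and packs spanning trees into the sample, so that some tree crosses a minimum cut at most twice. The second searches each tree for its best such cut, using dynamic trees [ST83].

Both steps have since been parallelized. Geissmann and Gianinazzi [GG18] obtained near-linear work and polylogarithmic span. Anderson and Blelloch [AB21] reduced the work to $O(m\log^2 n)$ using batched operations on rake-compress trees. Ikram, Brady, Anderson and Blelloch [IBAB25] extended and implemented batch queries and compressed path trees for this structure, and singled out minimum cut as the next application. Rake-compress trees can be made deterministic [AB24], and so can Karger's second step [GZ22]. The sampling in the first step is what keeps these parallel algorithms randomized.

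Removing the sampling was difficult even sequentially. Kawarabayashi and Thorup [KT19] achieved deterministic near-linear time for simple graphs. Li [Li21] achieved $m^{1+o(1)}$ time for weighted graphs, and Henzinger, Li, Rao and Wang [HLRW24] achieved near-linear time. These algorithms are sequential, and rest on local partitioning or expander decompositions. In parallel, Karger and Motwani [KM97] placed the problem in NC, using a large polynomial number of processors. To our knowledge, no deterministic algorithm with near-linear work and polylogarithmic span was known, even for simple graphs.

In this paper we give such an algorithm.

**Theorem 1.1.** *A minimum cut of a connected undirected graph with $n$ vertices, $m$ edges and positive integer weights can be computed deterministically in $m\log^{O(1)}n$ work and $\log^{O(1)}n$ span.*

It follows from a deterministic version of Karger's first step. Let $\lambda$ be the weight of a minimum cut.

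**Theorem 1.2.** *For every rational constant $\beta\ge1$, within the same bounds one can deterministically compute $\log^{O(1)}n$ spanning trees with the following property. Every cut of weight at most $\beta\lambda$ is crossed by at most $\lfloor2\beta\rfloor$ edges of one of the trees.*

The difficulty is that a sample must be accurate on a cut that we do not know. Suppose, however, that we have a *guide*: a tree that crosses the cut only polylogarithmically many times. Then the cut is a union of a few two-dimensional ranges, and a sample that is accurate on all ranges can be found deterministically. The algorithm has three parts.

1. **Guides from a packing (Section 3).** Arrange a large packing of spanning trees as the leaves of a binary tree. If a cut has few crossings on average in a block of leaves, the same is true in one half of the block. Guides for the two halves therefore let us sample the whole block and build new guides. Neither the number of guides nor their crossing bound grows from level to level.
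2. **A packing from guides (Section 4).** We grow all trees of the packing at once by Borůvka rounds. In each round, guides for the unfinished packing let almost every component find outgoing edges without overloading any edge.
3. **From guides to two crossings (Section 5).** One more deterministic sample reduces the crossing bound to $\lfloor2\beta\rfloor$.

***Earlier techniques.*** Viewing a cut that crosses a tree a few times as a union of rectangles is standard; see, e.g., [GMW20]. Izumi et al. [IEWM23] used deterministic nets for such rectangles in connectivity labeling. The term "guide tree" is from Abboud et al. [AKL+22]. Our divide and conquer is in the spirit of merge-and-reduce [Mat95], and it shrinks subproblems as in Eppstein's offline spanning tree algorithm [Epp94]. Chekuri and Quanrud [CQ17] compute implicit tree packings sequentially. Section 5 follows Li [Li21] in treating simple cuts by derandomized sampling and all other cuts by a light overlay. The new ingredients are the recursion that reproduces its own guides and the parallel construction of the packing.

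The exponents in our polylogarithmic factors are large, and we have not tried to reduce them. We report no implementation.

## 2 Background

### 2.1 Analysis and Models of Computation

***Work and span.*** We use the PRAM with work-span analysis [JaJ92]. The choice of PRAM variant affects only logarithmic factors. We call a computation *efficient* if it is deterministic, has span $\log^{O(1)}n$, and has work at most $\log^{O(1)}n$ times the size of its input. Here $n$ always refers to the original graph. Input weights, and all numbers that we compute, have polylogarithmically many bits.

***Parallel primitives.*** Sorting, prefix sums, list ranking, Euler tours, connected components and minimum spanning forests are efficient [JaJ92]. So is coloring a graph of maximum degree $\Delta$ with $\Delta+1$ colors [Lub93].

***Conventions.*** We merge parallel edges of the input graph $G=(V,E,w)$, so $2m\le n^2$. We assume that $n$ exceeds a constant depending on $\beta$, since smaller inputs can be solved by brute force. Let $\ell=\lceil\log_2n\rceil$, and fix a rational constant $\varepsilon\in(0,1/4)$ with

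$$2\beta\cdot\frac{(1+\varepsilon)^2(1+4\varepsilon)}{1-2\varepsilon}<\lfloor2\beta\rfloor+1. \tag{1}$$

***Deterministic rounding.*** The next lemma takes the place of random sampling. For a set $A$ of items, $p(A)$ denotes $\sum_{i\in A}p_i$.

**Lemma 2.1 (Rounding).** *There is an integer $K=O(\log^2n)$ for which the following holds. We are given items with values $p_i\ge0$ and a family of sets of items. There are at most $n^3$ items and at most $n^3$ item–set incidences, and each item is in polylogarithmically many sets. Then we can efficiently compute integers $z_i\in\{\lfloor p_i\rfloor,\lceil p_i\rceil\}$ such that every set $A$ of the family satisfies*
$$|z(A)-p(A)|\le\varepsilon\,p(A)+K.$$

The proof uses standard methods and is in the supplementary material. It is important that $K$ does not depend on the number of sets per item. All our instances have size $m\log^{O(1)}n\le n^3$. We mostly use two consequences:

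- If $p(A)\ge4K$, then $z(A)>0$.
- Always $z(A)\le\frac32p(A)+K$.

### 2.2 Cuts and Trees

An edge *crosses* a set $S\subseteq V$ if exactly one of its endpoints is in $S$. For a weighted multigraph $H$ on a subset of $V$, let $H(S)$ be the total weight of its edges that cross $S$. Tree edges have weight one, so $T(S)$ counts the crossings of a tree $T$. A *tree on $U$* is any tree with vertex set $U$. Its edges need not belong to $G$.

***Boxes.*** Root a tree $T$ on $U$ and number the vertices in preorder. A *box* of $T$ is an unordered pair of disjoint dyadic intervals of these numbers. An edge with both endpoints in $U$ *lies in* the box if it has one endpoint in each interval. Every such edge lies in at most $(\ell+1)^2$ boxes.

For any list of weighted edges on $U$ we can therefore efficiently build a *box table*. This is a sorted list of the nonempty boxes, each with its edges and their total weight. Define
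$$\rho(k)=\bigl(2\ell(2k+1)\bigr)^2.$$

**Lemma 2.2 (Box decomposition).** *If $T(S)\le k$, there are at most $\rho(k)$ boxes of $T$ such that every edge on $U$ crossing $S$ lies in exactly one of them, and no other edge lies in any of them. They can be computed in $\mathrm{poly}(k,\ell)$ time from the list of edges of $T$ that cross $S$.*

*Proof.* Either $S\cap U$ or its complement in $U$ is the symmetric difference of the subtrees below the listed edges. Each subtree is an interval of the preorder. Hence the order splits into at most $2k+1$ runs, each on one side of the cut. Split each run into at most $2\ell$ dyadic intervals, and take all pairs of intervals on opposite sides. ∎

***Compressed path trees.*** To *compress* a forest to a set $W$ of terminals, first keep only the terminals and the paths between them. Then replace each maximal path whose inner vertices are nonterminals of degree two by a single edge. This is the shape of the compressed path tree of [ABT20, IBAB25], and it is computed efficiently with Euler tours and list ranking.

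The result has at most $2|W|$ vertices and preserves connectivity among them. Its edges stand for edge-disjoint paths of the original forest. If one of its edges crosses $S$, then so does some edge of the corresponding path.

## 3 Guide Trees

We fix the parameters
$$\alpha=576K\ell^2,\qquad t=7K\ell\alpha,\qquad R=\rho(t+\alpha).$$
All three are polylogarithmic in $n$.

### 3.1 Resampling

The following lemma turns up to $2R$ trees into $R$ trees while improving their crossing bound.

**Lemma 3.1 (Resampling).** *Let $H$ be a weighted multigraph on $U\subseteq V$, with $m\log^{O(1)}n$ edges, in which every cut has weight at least $1$. Let $\mathcal T$ be a collection of at most $2R$ trees on $U$. We can efficiently compute $R$ spanning trees of $H$ with the following property. If $H(S)\le\alpha$ and $T(S)\le t+\alpha$ for some $T\in\mathcal T$, then one of the new trees crosses $S$ at most $t$ times.*

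*Proof.* We grow forests $F_1,\dots,F_R$, initially empty, for $\ell$ rounds. In a round, create an item $(j,e)$ for every $j\le R$ and every edge $e$ of $H$. Its value is $4K$ times the weight of $e$. Apply Lemma 2.1 with the following sets.

- For each $j$ and each component $C\ne U$ of $F_j$, the items $(j,e)$ such that $e$ crosses $C$.
- For each box of each tree in $\mathcal T$, the items $(j,e)$, over all $j$, such that $e$ lies in the box.

Each item is in $O(R\ell^2)$ sets. Extend $F_j$ to a maximal forest using the edges $e$ with $z_{(j,e)}>0$.

A set of the first kind has value at least $4K$, so its component receives an outgoing edge. Thus the number of components of each unfinished forest at least halves, and after $\ell$ rounds all forests are spanning trees.

Now let $S$ and $T$ be as in the statement. By Lemma 2.2, the items whose edges cross $S$ are partitioned by at most $\rho(t+\alpha)=R$ sets of the second kind. Their total value is at most $4KR\alpha$. So the number of edges crossing $S$ that one round adds to all the forests together is at most
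$$\tfrac32\cdot4KR\alpha+KR\le7KR\alpha.$$
Summing over the rounds gives $\sum_jF_j(S)\le7KR\alpha\ell=Rt$. Hence some $F_j(S)\le t$. ∎

### 3.2 Schedules

A packing may contain about $m$ trees, which is too many to write down. We let them share edges.

**Definition 3.2 (Schedule).** A *schedule* is a complete binary tree with $s$ leaves, called *slots*, in which every node $B$ stores a list $E_B$ of edges. For every slot $i$, the edges stored on the path from the root to $i$ must form a tree $T_i$ on $V$. The *size* of the schedule is $\sum_B|E_B|$.

We identify a node $B$ with the set of slots below it, and write
$$x_B(S)=\frac1{|B|}\sum_{i\in B}T_i(S).$$
The *load* of an edge is the fraction of slots whose tree uses it. Each copy of the edge stored at a node $B$ contributes $|B|/s$ to its load.

**Theorem 3.3 (Guides for a schedule).** *Given a schedule whose size and number of slots are $m\log^{O(1)}n$, we can efficiently compute for every node $B$ a set $V_B\subseteq V$ and at most $R$ trees on $V_B$, the* guides *of $B$, such that:*

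- *If $x_B(S)\le\alpha$, then some guide of $B$ crosses $S$ at most $t$ times.*
- *At the root, $V_B=V$ and the guides consist of stored edges.*

*Proof.* The construction is a top-down computation followed by a bottom-up one. Fix a vertex $o\in V$. Let $W_B$ consist of $o$ and the endpoints of all edges stored in the subtree of $B$, including $B$ itself.

***Top-down computation.*** We define a forest $P_B$ with vertex set $V_B\supseteq W_B$. At the root, $P_B$ is the edgeless forest on $V$. For a child $B'$ of $B$, let $P_{B'}$ be the compression of $P_B\cup E_B$ to $W_{B'}$. By induction, the edges of $P_B$ stand for edge-disjoint paths made of edges stored at proper ancestors of $B$.

For a slot $i\in B$, let $T_{B,i}$ be $P_B$ together with the edges stored on the path from $B$ to $i$. At the root this is $T_i$. Passing to a child only prunes and suppresses vertices that touch none of the remaining stored edges. Hence $T_{B,i}$ is a tree on $V_B$, and $T_{B,i}(S)\le T_i(S)$ for all $S$.

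Let $H_B$ be the average of the trees $T_{B,i}$ over $i\in B$. Explicitly, it contains $P_B$ with weight $1$, and each edge stored at a node $B''$ in the subtree of $B$ with weight $|B''|/|B|$. Then

$$\text{every cut of }H_B\text{ has weight at least }1,\qquad H_B(S)\le x_B(S). \tag{2}$$

Since $|V_B|\le2|W_B|$ below the root, the graphs $H_B$ on one level have total size $m\log^{O(1)}n$.

***Extending a guide.*** Let $B'$ be a child of $B$. Every component of $P_B\cup E_B$ contains a vertex of $W_{B'}$. Indeed, $T_{B,i}$ is connected for $i\in B'$, so a component without $o$ touches an edge stored in the subtree of $B'$. For later use, give each $v\in V_B$ a pointer to a vertex of $W_{B'}$ in its component.

It follows that for a guide $T$ of $B'$, the graph $T\cup P_B\cup E_B$ is connected on $V_B$. Let the *extension* $T^+$ be any spanning tree of it. The forest $P_B\cup E_B$ is contained in every $T_{B,i}$, so

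$$T^+(S)\le T(S)+x_B(S). \tag{3}$$

***Bottom-up computation.*** The only guide of a slot $i$ is $T_{i,i}$. It has the required property because $\alpha\le t$. For an internal node $B$, apply Lemma 3.1 to $H_B$ and the extensions of the guides of both children. The resulting trees are the guides of $B$.

Suppose $x_B(S)\le\alpha$. Since $x_B$ is the average of its values at the two children, some child $B'$ has $x_{B'}(S)\le\alpha$. By induction, $B'$ has a guide $T$ with $T(S)\le t$. By (3), $T^+(S)\le t+\alpha$, and by (2), $H_B(S)\le\alpha$. Lemma 3.1 now gives a guide of $B$ with at most $t$ crossings.

There are $O(\log n)$ levels, and the nodes of each level are processed in parallel. At the root $P_B$ is empty, so the guides consist of stored edges. ∎

## 4 Packing Spanning Trees

We now construct a schedule with small loads.

**Theorem 4.1 (Parallel packing).** *Let the edges of $G$ have capacities $u_e\ge1/m$, and suppose every cut has capacity at least $1$. We can efficiently compute a schedule of spanning trees of $G$, with fewer than $2m$ slots and size $O(m\log n)$, in which every edge $e$ has load at most $400K\ell\,u_e$.*

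### 4.1 State of the algorithm

We maintain a schedule with two kinds of edges.

- *Real* edges are edges of $G$ and may be stored at any node. The real edges of slot $i$ form a forest $F_i$.
- *Dummy* edges are stored only at slots. For each component $C$ of $F_i$ that does not contain $o$, slot $i$ stores one dummy edge from $o$ to a vertex of $C$.

We call such a pair $(i,C)$ a *query* and represent it by its dummy edge. Let $D$ be the number of queries. Loads refer to real edges only. We start with one slot, no real edges and $n-1$ dummy edges, and we run rounds until $D=0$.

Let $s_{\max}$ be the smallest power of two that is at least $m$. A round begins by *refining* the schedule. While $D<16m$ and $s<s_{\max}$, we give every slot two children and move a copy of its dummy edges to each child. This doubles $D$ and $s$ and leaves the loads unchanged. After refining,

$$D\le32m,\qquad\text{and either }D\ge16m\text{ or }s=s_{\max}. \tag{4}$$

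The schedule has at most $3\ell$ levels. We then apply Theorem 3.3 to it, dummy edges included.

### 4.2 Batch Cut Queries

A query $(i,C)$ *stops* at the lowest ancestor $B$ of $i$ with $x_B(C)>\alpha$. If there is no such ancestor, the query *escapes*. A component may be large, so we never list its vertices. We describe it by the few edges in which it crosses a guide.

**Lemma 4.2 (Batch cut queries).** *For all queries together, we can efficiently compute the following.*

- *For a query $(i,C)$ that stops: the node $B$ where it stops, an extension on $V_B$ that crosses $C$ at most $t$ times, and the list of these crossings.*
- *For a query $(i,C)$ that escapes: a guide of the root that crosses $C$ at most $t$ times, and the list of these crossings.*

*Proof.* For every internal node $B$ and every extension on $V_B$, build a box table for the edges of $H_B$ and one for the edges of each guide of $B$. The tables have total size $m\log^{O(1)}n$.

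Each query climbs from its slot, carrying a guide of the current node and the list of its at most $t$ crossings. At the slot we have $x_i(C)=1$, and the list consists of the query's dummy edge.

Suppose the query moves to a node $B$, carrying a guide $T$ of a child. The edges stored at $B$ and above are real edges of $F_i$, so none of them crosses $C$. This has two consequences. First, $H_B(C)=x_B(C)$. Second, the crossings of $T^+$ are exactly the listed edges that remain in $T^+$.

Lemma 2.2 and the table for $H_B$ therefore give $x_B(C)$. If $x_B(C)>\alpha$, the query stops. Otherwise Theorem 3.3 guarantees a guide of $B$ with at most $t$ crossings. We find it by counting crossings in the other tables, read off its crossing edges, and continue. Each step takes polylogarithmic time per query. ∎

### 4.3 Selecting edges

Call an edge *light* if $u_e<1/s$. Each query now offers values to edges that cross its component.

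- If $(i,C)$ stops at $B$, it considers the real edges stored in the subtree of $B$ that cross $C$. It offers each of them $2/\alpha$ times its weight in $H_B$.
- If $(i,C)$ escapes, it offers $2u_e$ to each edge $e$ of $G$ that crosses $C$ and is not light.

A query is *served* if its offers total at least $1$.

**Lemma 4.3 (Progress).** *At least $D/2$ queries are served.*

*Proof.* Suppose $(i,C)$ stops at $B$ and is not served. Then real edges contribute less than $\alpha/2$ to $x_B(C)>\alpha$, so dummy edges contribute more than $\alpha/2$.

Let $D_B$ be the number of dummy edges stored below $B$. They have total weight $D_B/|B|$ in $H_B$. Each has $o$ as an endpoint, so it crosses the component of at most one query of slot $i$. Hence slot $i$ has at most $2D_B/(\alpha|B|)$ unserved queries that stop at $B$. Summing over $i\in B$, and then over the nodes of all $3\ell$ levels, gives at most $6\ell D/\alpha\le D/4$ such queries.

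Suppose instead that $(i,C)$ escapes and is not served. The cut $C$ has capacity at least $1$, so the light edges crossing it have capacity more than $1/2$. All light edges together have capacity less than $m/s$, and each crosses at most two components of a slot. So there are at most $4m/s$ such queries per slot, and at most $4m$ in all. By (4), either $4m\le D/4$, or $s\ge m$ and no edge is light. ∎

**Lemma 4.4 (Demand).** *The offers made to an edge $e$ of $G$, including those to its stored copies, total at most*
$$4s\,u_e+\frac{12\ell}{\alpha}\,s\cdot\mathrm{load}(e).$$
*If $e$ receives an offer, then $u_e\ge1/s$.*

*Proof.* In each slot, $e$ crosses at most two components. The escaping queries thus offer it at most $2s\cdot2u_e$.

Consider a copy of $e$ stored at $B''$, and an ancestor $B$ of $B''$, possibly $B''$ itself. At most $2|B|$ queries stopping at $B$ make an offer to this copy, each of value $(2/\alpha)|B''|/|B|$. There are at most $3\ell$ choices of $B$, so the copy receives at most $12\ell|B''|/\alpha$. The sizes $|B''|$ of all copies of $e$ sum to $s\cdot\mathrm{load}(e)$.

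For the last claim, only edges that receive an offer are ever stored. The first offer to an edge therefore comes from an escaping query, at a time when the edge is not light. Since $s$ never decreases, it does not become light later. ∎

***Making the offers sparse.*** There may be too many offers to list. By Lemmas 4.2 and 2.2, however, each query makes its offers to all the edges in at most $\rho(t)$ entries of one box table. For a query that stops at $B$, this is a table of the real stored edges in $H_B$. For a query that escapes, it is a table of the edges of $G$ that are not light, built for a guide of the root.

All queries that use a given table entry offer the same values to its edges. Suppose that $k$ queries use an entry whose edges $f$ are offered the values $v_f$, and let $v=\sum_fv_f$. Partition the interval $[0,kv)$ in two ways:

- into $k$ consecutive pieces of length $v$, one for each query;
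- into consecutive pieces of length $kv_f$, one for each edge $f$.

Replace the offer of a query to $f$ by the length of the overlap of their pieces. The total of every query and of every edge is unchanged, and offers still go only to crossing edges. The number of nonzero offers is now at most $k$ plus the number of edges in the entry. Over all entries, $m\log^{O(1)}n$ offers remain, and they are computed by prefix sums and sorting.

***Rounding the offers.*** Multiply the remaining offers by $4K$ and apply Lemma 2.1, with one set for each query and one for each edge of $G$. Every served query obtains an offer with positive rounded value, and *selects* the edge of one such offer.

By Lemma 4.4, the number of queries that select $e$ is at most
$$24Ks\,u_e+\frac{72K\ell}{\alpha}\,s\cdot\mathrm{load}(e)+K.$$
If $e$ is selected at all, then $K\le Ks\,u_e$. Since $72K\ell/\alpha=1/(8\ell)$, storing selected edges at the slots that selected them gives

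$$\mathrm{load}_{\mathrm{new}}(e)\le\Bigl(1+\frac1{8\ell}\Bigr)\mathrm{load}(e)+25K\,u_e. \tag{5}$$

***Linking.*** For each edge selected in slot $i$, we find the components of $F_i$ that contain its endpoints. To do so, follow the pointers from the proof of Theorem 3.3, from the root down to $V_i$, and look up the component in $T_{i,i}$ with its dummy edges removed.

Store at slot $i$ a maximal set of its selected edges that keeps $F_i$ acyclic. Keep one old dummy edge for each new component that does not contain $o$, and delete the other dummy edges. This ends the round.

### 4.4 Proof of Theorem 4.1

Every served component is merged with another component. By Lemma 4.3, linking thus decreases $D$ by at least $D/4$.

The ratio $D/s$ starts below $n$, is unchanged by refining, and shrinks by a factor of at least $4/3$ in each round. If it is positive, it is at least $1/s_{\max}\ge1/n^2$. Since $(4/3)^{8\ell}>n^3$, we reach $D=0$ within $8\ell$ rounds.

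By (4), each round stores at most $32m$ real edges. So the schedule always has size $O(m\log n)$, and every round takes $m\log^{O(1)}n$ work and polylogarithmic span. Iterating (5) from zero bounds the final load of $e$ by
$$25Ku_e\cdot8\ell\left(\Bigl(1+\frac1{8\ell}\Bigr)^{8\ell}-1\right)\le400K\ell\,u_e. \qquad ∎$$

The cut condition was used only in Lemma 4.3. If it fails, we can stop after $8\ell$ rounds, and the work and span bounds still hold.

## 5 Computing the Minimum Cut

### 5.1 Proof of Theorem 1.2

***Scaling.*** Let $\mu$ be the weight of the lightest edge of a maximum spanning tree. Then $\mu\le\lambda\le m\mu$. We try the $O(\log n)$ values $g=2^j\mu\le m\mu$ in parallel and output the trees from all trials. A trial is abandoned if dummy edges remain after $8\ell$ rounds.

It suffices to analyze the trial with $g\le\lambda<2g$. Divide all weights by $g$, so that $1\le\lambda<2$, and cap them at $2\beta$. Capping changes neither $\lambda$ nor the weight of any cut of weight at most $\beta\lambda$. Fix such a cut $S$.

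***Finding a guide.*** Apply Theorem 4.1 with $u_e=\max(w_e,1/m)$. The cut $S$ has capacity at most $\beta\lambda+1<2\beta+1$. At the root $B$ of the resulting schedule,
$$x_B(S)\le400K\ell(2\beta+1)\le\alpha,$$
because $n$ is large. Theorem 3.3 gives at most $R$ spanning trees of $G$, one of which satisfies $T(S)\le t$. We perform the remaining steps for each of these trees, and analyze this one.

***Building a skeleton.*** Let $\tau=\lceil t/\varepsilon\rceil$, and let $Q$ be the least multiple of $\tau$ with $Q\ge K\rho(\tau)/\varepsilon$. Apply Lemma 2.1 to the edges of $G$, with values $Qw_e$ and one set for each box of $T$.

Let $M$ be the unweighted multigraph with $z_e$ copies of each edge $e$, plus $2Q/\tau$ further copies of each edge of $T$. It has $O(Qm)$ edges. Put $c=(1-2\varepsilon)Q\lambda$.

Every cut $S'$ satisfies $M(S')\ge c$. If $T(S')\le\tau$, then Lemmas 2.1 and 2.2 give
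$$M(S')\ge(1-\varepsilon)Q\lambda-K\rho(\tau)\ge c.$$
If $T(S')>\tau$, the extra copies of $T$ alone contribute more than $2Q>c$.

For our fixed cut, the same two lemmas give

$$M(S)\le(1+\varepsilon)Q\beta\lambda+\varepsilon Q+\frac{2Qt}{\tau}\le(1+4\varepsilon)\beta Q\lambda. \tag{6}$$

***Packing the skeleton.*** We finish with the usual greedy packing [PST95, Kar00]. Write $|M|$ for the number of edges of $M$, and choose an integer $N=O(Q\log n)$ with $N\ge Q\ln|M|/\varepsilon^2$. Compute $N$ spanning trees of $M$ one after another. Each is a minimum spanning tree with respect to the number of times that each edge has been used so far. These are the trees that we output. Since $N$ is polylogarithmic, this step is efficient.

For the analysis, give an edge that has been used $k$ times the length $(1+\varepsilon)^k$. Each new tree is a minimum spanning tree for these lengths, and we claim that its length is at most $2/c$ times the total length.

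Suppose the edges of length at most $\theta$ form $q\ge2$ components. Then the tree has $q-1$ edges longer than $\theta$, while $M$ has at least $qc/2$ such edges. If $q=1$, the tree has no such edge. Integrating over $\theta$ proves the claim.

Each tree therefore multiplies the total length by at most $1+2\varepsilon/c$. Using $\ln(1+\varepsilon)\ge\varepsilon/(1+\varepsilon)$ and $c\le2Q$, no edge is used more than
$$\frac{\ln|M|+2\varepsilon N/c}{\ln(1+\varepsilon)}\le(1+\varepsilon)^2\,\frac{2N}{c}$$
times. By (6), the average number of crossings of $S$ over the $N$ trees is at most the left side of (1). So one tree crosses $S$ at most $\lfloor2\beta\rfloor$ times. ∎

### 5.2 Proof of Theorem 1.1

We use Karger's second step in the following form. A short proof is in the supplementary material.

**Lemma 5.1 (Two crossings).** *Given a spanning tree $T$ of $G$, a lightest cut $S$ with $T(S)\le2$ can be computed efficiently.*

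Apply Theorem 1.2 with $\beta=1$. Run Lemma 5.1 on each resulting tree, with the original weights, and return the lightest cut found. One of the trees crosses a minimum cut at most twice, so the returned cut is minimum. ∎

## 6 Conclusion

We have shown that minimum cuts, and the spanning trees that reveal all near-minimum cuts, can be computed deterministically in near-linear work and polylogarithmic span. The algorithm replaces sampling by a bottom-up computation of guide trees. It uses batches of cut queries on the same guides to build the tree packing that this computation needs.

A natural next step is to bring the work closer to the randomized bound of $O(m\log^2n)$. Another is to treat cuts of all sizes. Our number of boxes is quadratic in the number of crossings, so the method as given handles only cuts within a polylogarithmic factor of the minimum. It does not yield a deterministic cut sparsifier.

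## Supplementary Material

### A Deterministic Rounding

The proof combines bit-by-bit rounding [LSV86] with conditional expectations [Rag88]. See [GGR23] for more general parallel results of this kind.

*Proof of Lemma 2.1.* Let $b=3\ell$ and $\eta=\varepsilon/(2b)$, and choose an integer $h=O(\log^3n)$ with $h\ge4\ln(2n^3)/\eta^2$. First truncate all values to multiples of $2^{-b}$. This lowers the value of any set by at most $1$.

For $j=b,b-1,\dots,1$, call an item *odd* if its current value is an odd multiple of $2^{-j}$. We add $\sigma_i2^{-j}$ to each odd item $i$, for a sign $\sigma_i\in\{-1,1\}$ chosen below. At the end, every value is $\lfloor p_i\rfloor$ or $\lceil p_i\rceil$.

***Choosing the signs.*** Split the odd items of each set into *chunks* of size $h$, with at most one smaller chunk. Join two items if they share a chunk. This graph has polylogarithmic degree, so we can efficiently color it with polylogarithmically many colors.

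Put $\gamma=\eta/2$, treat undecided signs as $0$, and define
$$\Phi=\sum_{\text{chunks }X}\Bigl(\prod_{i\in X}(1+\gamma\sigma_i)+\prod_{i\in X}(1-\gamma\sigma_i)\Bigr).$$
Initially $\Phi\le2n^3$. Process the color classes one after another. Since $\Phi$ is affine in each sign, an item can always choose a sign that does not increase it. Items of one color share no chunk, so their effects add, and they can choose simultaneously.

At the end, each product is at most $2n^3$. Using $\ln(1+y)\ge y-y^2$ for $|y|\le1/2$, every chunk $X$ satisfies
$$\Bigl|\sum_{i\in X}\sigma_i\Bigr|\le\gamma h+\frac{\ln(2n^3)}{\gamma}\le\eta h.$$

***The error.*** Every odd item has value at least $2^{-j}$. So step $j$ changes a set of current value $p$ by at most $\eta p+\eta h2^{-j}$. Summing over the steps, and including the truncation,
$$(1-\eta)^b\,p(A)-\eta h-1\;\le\;z(A)\;\le\;(1+\eta)^b\bigl(p(A)+\eta h\bigr).$$
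Since $(1+\eta)^b\le1+\varepsilon$ and $(1-\eta)^b\ge1-\varepsilon$, we may take $K=\lceil2\eta h\rceil+1=O(\log^2n)$. ∎

### B Cuts with Two Crossings

We use the heavy-path formulation of [BMS20] and evaluate it by batched range minima, as in [GG18].

*Proof of Lemma 5.1.* Number the tree edges $1,\dots,n-1$ along a heavy-path decomposition. For each edge $e$ of $G$, the tree path $\pi_e$ between its endpoints is then a union of $O(\log n)$ intervals. Add an index $0$ that belongs to no path.

For $a\ge1$ and $b\ne a$, there is exactly one cut whose crossing tree edges are $\{a,b\}\setminus\{0\}$. Its weight is
$$f(a,b)=\sum_ew_e\bigl([a\in\pi_e]+[b\in\pi_e]-2[a\in\pi_e][b\in\pi_e]\bigr).$$
Thus $f$ is a weighted sum of the indicators of $O(m\log^2n)$ rectangles. Add a prohibitively large weight at each diagonal point. It remains to minimize the resulting function.

Regard $a$ as time, and build a segment tree over the index $b$. A rectangle adds an offset to $O(\log n)$ nodes during an interval of time. The *value* of a node is its own offset plus the minimum of the values of its children. The value of a leaf is just its offset.

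Each value is a step function of time, and a rectangle creates breakpoints at only $O(\log n)$ nodes, ancestors included. We compute these functions level by level from the leaves, by sorting and prefix sums. Their total size is $O(m\log^3n)$.

The minimum of the root's function over $a\ge1$ is the desired weight. Descending the segment tree at a minimizing time $a$ recovers $b$, and hence the cut. ∎
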